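# Lagrangian Connected Sums with Rational Homology Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Closed orientable three-manifolds with at most one prime summand of positive first Betti number are considered. It is proved that such a manifold has a Lagrangian embedding into $\mathbb C^3$ if and only if it is the product of a circle with a surface or has $S^1\times S^2$ as a summand. No monotonicity is assumed. In particular, $T^3\#\mathbb{RP}^3$ has no Lagrangian embedding into $\mathbb C^3$. The proof uses holonomies along boundaries of holomorphic discs, for a local system with a defect on a single sheet of an infinite cyclic cover.

## 1 Introduction

This paper concerns the question of which closed, connected, orientable three-manifolds $L$ embed into $\mathbb C^3$ as Lagrangian submanifolds.

By Gromov's theorem [9], the first Betti number of $L$ must be positive. The products $S^1\times\Sigma$, with $\Sigma$ a closed orientable surface, do embed, and Fukaya [6] and Irie [10] proved that no other prime manifold does. On the other hand, Ekholm, Eliashberg, Murphy and Smith [4] showed that $L\#(S^1\times S^2)$ embeds for every $L$.

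What remains is the case of connected sums without a summand $S^1\times S^2$; see [6, Problem 11.1], [13, Question 2.1] and [5, Question 5]. Monotone embeddings of such sums are excluded by Evans and Kędra [5], whose work builds on Damian's Floer homology of the universal cover [3]. Without monotonicity, Li [11] has recently excluded connected sums of aspherical spin manifolds of even dimension. As he points out, his result does not apply to most three-manifolds.

Our main result, whose proof is completed in Section 6, decides the question whenever at most one summand contributes to the first Betti number.

**Theorem.** *Let $L$ be a closed, connected, orientable three-manifold with at most one prime summand of positive first Betti number. Then $L$ has a Lagrangian embedding into $\mathbb C^3$ if and only if $L\cong S^1\times\Sigma$, or $S^1\times S^2$ is a summand of $L$.* $\Box$

The Theorem covers every manifold with $b_1=1$. It also covers every sum of an aspherical manifold with any number of lens spaces, Poincaré spheres or aspherical rational homology spheres.

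A prime orientable manifold with $b_1>0$ is either $S^1\times S^2$ or aspherical. In view of the results quoted above, we therefore have to consider a Lagrangian
$$L=N\#Q\subset\mathbb C^3,\qquad N\text{ aspherical},\quad Q\text{ a rational homology sphere},\tag{1}$$
and to show that $N\cong S^1\times\Sigma$ and $Q\cong S^3$.

The facts that we take from Floer theory are listed in Section 2. In Section 3 we use local systems that ignore $Q$ to find a non-zero central element $Z\in\mathbb C[\pi_1N]$ of Maslov index two. This identifies $N$. The element $Z$ must vanish in every unobstructed local system on which $\pi_1Q$ acts trivially.

To detect $Q$ we pass to the infinite cyclic cover defined by the Maslov class. It contains one copy of $Q$ on each sheet, and we let just one of these copies act non-trivially. This *defect* forces the curvature of Maslov index two to vanish. Far away from the defect, however, that curvature is given by $Z$.

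The difficulty lies in the discs of Maslov index zero, which are absent in the monotone case. They do no harm if the defect has rank one (Section 4). In general we cancel their contribution by imposing complementary boundary conditions at the two ends of the cover (Sections 5 and 6). Section 7 describes the cases that are not decided here.

## 2 Holomorphic discs and generalized holonomies

In this section we introduce the operations defined by holomorphic discs, state the properties we use, and draw some formal consequences.

### 2.1 Coefficient systems

Let $L\subset\mathbb C^3$ be a closed, connected, oriented Lagrangian. Choose a spin structure and put $\pi=\pi_1L$. The symplectic area $\omega$ and the Maslov index $\mu$ are homomorphisms on $H_2(\mathbb C^3,L)=H_1(L)$. Since $\mu$ is even, we obtain a homomorphism $\nu=\mu/2:\pi\to\mathbb Z$.

Let $B$ be a complex representation of $\pi$, of any dimension. We write $\Omega^*(L;B)$ for the equivariant $B$-valued forms on the universal cover which locally take values in finite-dimensional subspaces. This complex computes $H^*(L;B)$ and is an exact functor of $B$.

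A *coefficient system* is a graded unital algebra $R=\bigoplus_{j\in\mathbb Z}R_j$ together with a homomorphism $\rho:\pi\to R^\times$ such that $\rho(g)\in R_{\nu(g)}$. The group $\pi$ acts on $R$ by conjugation. We set
$$C(R)=\Omega^*(L;R),$$
and give $\Omega^p(L;R_j)$ the total degree $p+2j$.

### 2.2 The operations

Let $\Lambda$ be the ring of finite sums $\sum_{\lambda\ge0}a_\lambda T^\lambda$, with $a_\lambda\in\mathbb C$, modulo $T^E$. The cutoff $E$ is fixed below. Let $\Lambda_+$ be the ideal of sums with $a_0=0$. Dots stand for terms of higher order in $T$, and $\varepsilon>0$ is a lower bound for the area of a non-constant holomorphic disc.

Let $\mathcal M_{k+1}(\beta)$ be the moduli space of stable discs of class $\beta$ with $k+1$ boundary marked points. Lift the boundary of a disc to the universal cover, starting at the zeroth marked point. Let $g\in\pi$ carry the initial point of the lift to its end point. Evaluating forms at the lifted marked points, one defines
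$$m_{k,\beta}(c_1,\dots,c_k)=\pm(\mathrm{ev}_0)_*\big(\mathrm{ev}_1^*c_1\cdots \mathrm{ev}_k^*c_k\;\rho(g)\big),\qquad m_k=\sum_\beta T^{\omega(\beta)}m_{k,\beta}.\tag{2}$$
These are the terms of a generalized holonomy, or iterated integral [2], along the boundaries of the discs.

For $\beta=0$ one takes the exterior derivative and the wedge product, with the usual signs. We write $d=m_{1,0}$. The operation $m_{k,\beta}$ has total degree $2-k$ and raises the $R$-degree by $\nu(\beta)$. It commutes with homomorphisms of coefficient systems.

We take the following facts from Floer theory.

**(F1)** The $m_k$, $k\geq0$, satisfy the curved $A_\infty$ relations on $C(R)\otimes\Lambda$.

For $b\in C(R)\otimes\Lambda_+$ of total degree one, put
$$\mathcal K(b)=\sum_k m_k(b,\dots,b),\qquad d_bc=\sum m_k(b,\dots,b,c,b,\dots,b).$$
We call $\mathcal K(b)$ the *curvature* of $b$. We call $b$ a *bounding cochain* if $\mathcal K(b)=0$.

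**(F2)** There is a constant $e>0$, depending only on $L$, with the following property. If $E>e$ and $b$ is a bounding cochain, then $d_by=T^e\cdot1+\cdots$ for some $y\in C(R)\otimes\Lambda$ of odd degree.

**(F3)** The perturbations used to define (2) can be chosen to be pulled back from the spaces $\mathcal M_0(\beta)$ of unmarked discs, which have virtual dimension $\mu(\beta)$.

We fix $E>e$ and perturbations as in (F3).

Properties (F1) and (F3) come from Fukaya's construction [7]. Property (F2) expresses the displaceability of $L$ and is independent of the perturbation [8]. Its formulation by chains on the loop space, which covers all coefficients at once, is due to Fukaya and Irie [6,10].

The references [7,8] are written for scalar coefficients. Their identities follow from Stokes' theorem and the gluing of discs, and both are unaffected by the factor $\rho(g)$. Indeed, this factor is locally constant. If a loop with deck transformation $g'$ is inserted at a marked point, the later marked points are translated by $g'$, and $g$ becomes $g'g$. Equivariance gives
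$$c(g'x)\,\rho(g'g)=\rho(g')\,c(x)\,\rho(g),$$
so insertion of loops corresponds to composition of the operations (2). For the same mechanism in string topology see [1].

### 2.3 Curvature

The $A_\infty$ relations give the Bianchi identity $d_b\mathcal K(b)=0$. Suppose that $\mathcal K(b)=T^\lambda\kappa+\cdots$. Then $\kappa$ is closed, $d_b^2\equiv0 \bmod T^\lambda$, and
$$d_b^2c=\pm T^\lambda[\kappa,c_0]+\cdots\qquad\text{for even }c=c_0+\cdots.\tag{3}$$

**Lemma 1.** *Let $(R,\rho)$ be a coefficient system.*

(a) *Either there is a bounding cochain, or there is a $b$ for which the leading coefficient $\kappa$ of $\mathcal K(b)$ is not exact.*

(b) *If $R\ne0$ and $H^{\rm odd}(L;R)=0$, there is no bounding cochain.*

(c) *Let $B\subset R$ be a graded two-sided ideal with $H^{\rm odd}(L;B)=0$. If $\mathcal K(b)=T^\lambda\kappa+\cdots$, then $[\kappa,\phi]$ is exact for every $\phi\in H^0(L;B)$.*

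*Proof.* In each induction below the exponents lie in a finitely generated monoid and are smaller than $E$. Each induction therefore terminates.

(a) Start with $b=0$. As long as the leading term of the curvature has the form $T^\lambda dc$, replace $b$ by $b-T^\lambda c$. This raises the order of the curvature.

For (b) and (c) we use one observation. Assume that the odd cohomology vanishes and that $d_b^2\equiv0 \bmod T^\lambda$. If $y$ is odd and $d_by\equiv0\bmod T^\lambda$, then
$$y=d_bw+T^\lambda y',\tag{4}$$
where the order of $w$ is at least that of $y$. Indeed, a leading coefficient of $y$ of order less than $\lambda$ is closed, hence exact, and can be removed by subtracting a term $d_bw$.

(b) Apply (4) with $\lambda=e$ to the element $y$ of (F2). Since $d_b^2=0$, we find $T^ed_by'=T^e\cdot 1+\cdots$. Thus the zero-form $1$ is exact, which is absurd.

(c) The subspace $C(B)\otimes\Lambda$ is preserved by $d_b$. Apply (4) in this subspace to $y=d_b\phi$, which has positive order. Then $c=\phi-w$ satisfies $c=\phi+\cdots$ and $d_bc=T^\lambda y'$. The claim follows from (3). $\Box$

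## 3 The aspherical summand

In this section we construct the central element $Z$ and identify $N$. The argument adapts the one given for aspherical Lagrangians in [6,10].

From now on $L$ is as in (1). We write $\Gamma=\pi_1N$ and $G=\pi_1Q$, so that $\pi=\Gamma*G$. Since $H_1(Q)$ is finite, $\nu$ factors through $\Gamma$. We use it to grade the group algebra $\mathbb C\Gamma$.

Let $V$ be a graded $\mathbb C\Gamma$-module. Let $\mathrm{Hom}_j(\mathbb C\Gamma,V)$ be the space of linear maps that raise the degree by $j$. Sending $f$ to the function $\gamma\mapsto\gamma^{-1}f(\gamma)$ identifies this space with the coinduced module $\mathrm{Map}(\Gamma,V_j)$.

The $\Gamma$-cover of $L$ is obtained from the contractible universal cover of $N$ by replacing balls with rational homology balls. It is therefore acyclic over $\mathbb C$, and Shapiro's lemma gives
$$H^p\big(L;\mathrm{Hom}_j(\mathbb C\Gamma,V)\big)=0\qquad(p>0).\tag{5}$$

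In particular, consider $\mathcal E=\bigoplus_j\mathrm{Hom}_j(\mathbb C\Gamma,\mathbb C\Gamma)$. It is a coefficient system, with $\Gamma$ acting by left multiplication and $G$ acting trivially. Its cohomology is concentrated in form degree zero and consists of the right multiplications by elements of $\mathbb C\Gamma$.

**Proposition 2.** *There is a non-zero central element $Z\in\mathbb C\Gamma$ of degree one with the following property. If a coefficient system $(R,\rho)$ has a bounding cochain and $\rho$ is trivial on $G$, then $\rho(Z)=0$.*

*Proof.* By Lemma 1(a) and (b), there is a cochain $b_0$ for $\mathcal E$ whose curvature has a non-exact leading coefficient $\kappa$. The total degree of $\kappa$ is two, and its two-form component is exact by (5). Its zero-form component is therefore right multiplication by a non-zero element $Z$ of degree one. Exact elements have no zero-form component, so Lemma 1(c), with $B=\mathcal E$, shows that $Z$ is central.

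Now let $b$ be a bounding cochain for $(R,\rho)$. Put $B=\bigoplus_j\mathrm{Hom}_j(\mathbb C\Gamma,R)$, and form the coefficient system
$$\begin{pmatrix}R&B\\0&\mathcal E\end{pmatrix}.$$
The diagonal cochain $b\oplus b_0$ has curvature $0\oplus\mathcal K(b_0)$. By (5), Lemma 1(c) applies to the ideal $B$. Take for $\phi$ the linear extension $\mathbb C\Gamma\to R$ of $\rho$, which is invariant. We obtain $\phi(aZ)=0$ for all $a\in\mathbb C\Gamma$. Hence $\rho(Z)=0$. $\Box$

**Corollary 3.** *We have $N\cong\Sigma\times S^1$, with $\Sigma$ of positive genus, and $\nu$ is induced by the projection to $S^1$.*

*Proof.* Let $g$ lie in the support of $Z$. Then $\nu(g)=1$, and the centralizer $H$ of $g$ has finite index in $\Gamma$. Let $K$ be the kernel of $\nu$ on $\Gamma$. Since $H=(H\cap K)\times\langle g\rangle$, the group $H\cap K$ is finitely generated, and so is $K$.

By Stallings' fibration theorem [14], $\nu$ is induced by a fibration of $N$ over the circle. Its fibre $\Sigma$ has fundamental group $K$, and has positive genus because $N$ is aspherical. Conjugation by $g$ fixes a positive power of every element of $K$. Roots in $K$ are unique, so this conjugation is the identity. The monodromy is therefore isotopic to the identity. $\Box$

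We write $\Gamma=K\times\langle z\rangle$, with $\nu(z)=1$, and $Z=Z'z$. Here $Z'$ is a non-zero central element of $\mathbb CK$. In genus one it is a Laurent polynomial. In higher genus it is a scalar, because all non-trivial conjugacy classes of $K$ are infinite. In both cases we can fix a character $\psi:K\to\mathbb C^\times$ with
$$\psi(Z')\neq0.\tag{6}$$

## 4 A defect of rank one

In this section we show that $H_1(Q;\mathbb Z)=0$. This special case exhibits the idea of the proof and does not use (F3).

Suppose that $\chi:G\to\mathbb C^\times$ is a non-trivial character. We keep the algebra $\mathcal E$ and the action of $\Gamma$. We now let $q\in G$ act by the scalar $\chi(q)$ on the degree-zero part of $\mathbb C\Gamma$, and by the identity in all other degrees. Call the resulting coefficient system $(\mathcal E,\rho_\chi)$.

Its cohomology in total degree two is $H^2(L;\mathcal E_0)\oplus H^0(L;\mathcal E_1)$. Both summands vanish:

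- The operators $\rho_\chi(q)$ are central in $\mathcal E_0$. Thus $H^2(L;\mathcal E_0)=0$, by (5).
- An element of $H^0(L;\mathcal E_1)$ is right multiplication by some $a$ of degree one, and it commutes with every $\rho_\chi(q)$. Evaluation at $1\in\mathbb C\Gamma$ gives $a=\chi(q)a$, so $a=0$.

By Lemma 1(a) there is a bounding cochain.

Let $J\subset\mathcal E$ be the ideal of operators that vanish on all but finitely many homogeneous parts of $\mathbb C\Gamma$. The bounding cochain descends to $\mathcal E/J$, where $\rho_\chi$ is trivial on $G$. Left multiplication by $Z$ is non-zero on every homogeneous part, so it does not belong to $J$. This contradicts Proposition 2.

## 5 Discs of Maslov index zero

In this section we solve the curvature equation of Maslov index zero on the cyclic cover, in the absence of a defect. The solutions will serve as boundary conditions in Section 6.

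### 5.1 The curvature of index zero

By (F3), $m_{k,\beta}=0$ if $\mu(\beta)<0$. The operations with $\mu(\beta)=0$ therefore define an $A_\infty$ structure on $\Omega^*(L;R_0)\otimes\Lambda$ by themselves.

For $b\in\Omega^1(L;R_0)\otimes T^\varepsilon\Lambda$, let $F(b)$ be the curvature in this structure. It is a two-form, and for degree reasons
$$\mathcal K(b)-F(b)\in\Omega^0(L;R_1)\otimes\Lambda.\tag{7}$$
For $\lambda\ge\varepsilon$, the Bianchi identity and multilinearity give
$$F(b)\equiv0\bmod T^\lambda\ \Longrightarrow\ dF(b)\equiv0\bmod T^{\lambda+\varepsilon},\tag{8}$$
$$\delta\equiv0\bmod T^\lambda\ \Longrightarrow\ F(b+\delta)\equiv F(b)+d\delta\bmod T^{\lambda+\varepsilon}.\tag{9}$$

### 5.2 The cyclic cover

Let $\hat L$ be the cover of $L$ defined by $\nu$. It is the connected sum of $\Sigma\times\mathbb R$ with copies $Q_n$ of $Q$, for $n\in\mathbb Z$.

Choose a function $\sigma$ on $\hat L$ that rises from $0$ to $1$ across a collar $\Sigma\times(t,t')$ disjoint from the $Q_n$, and is locally constant elsewhere. The form $\theta=d\sigma$ has compact support.

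Let $\xi_i,\eta_i$ be closed one-forms representing a symplectic basis of $H^1(\Sigma)$. We pull them back to $L$ and $\hat L$ by maps that are constant on the copies of $Q$.

For a unital algebra $A$, let $A^{\mathbb Z}$ be the algebra of all sequences $(a_n)_{n\in\mathbb Z}$ in $A$. We identify $A$ with the constant sequences. Define a coefficient system by
$$R(A)=\bigoplus_jA^{\mathbb Z}S^j,\qquad (SaS^{-1})_n=a_{n-1},$$
$$\rho_0(kz^n)=\psi(k)S^n\quad(k\in K),\qquad\rho_0(G)=1.$$

Taking the zeroth entry of a sequence embeds $D^*=\Omega^*(L;\mathbb C^{\mathbb Z})$ into the forms on $\hat L$. By Shapiro's lemma, its cohomology is $H^*(\hat L)=H^*(\Sigma)$. The *flux*
$$p(c)=\int_{\hat L}\theta\wedge c,\qquad c\in D^2,$$
vanishes on exact forms and identifies $H^2(D)$ with $\mathbb C$.

By (2), the operations of index zero on $D^*\otimes A\subset C(R(A))$ are obtained from those on $D^*$ by multiplying the coefficients in $A$ in their given order.

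**Lemma 4.** *For every $b\in D^1\otimes A\otimes T^\varepsilon\Lambda$, the flux $p(F(b))$ is a sum of commutators. The same holds term by term if $b$ is a formal series in non-commuting variables.*

*Proof.* It is enough to show that, for $\mu(\beta)=0$ and $c_1,\dots,c_k\in D^1$,
$$\sum_{\text{cyclic permutations}}p\big(m_{k,\beta}(c_1,\dots,c_k)\big)=0.\tag{10}$$
For $k=0$ the sum has a single term. For $\beta=0$, equation (10) follows from Stokes' theorem and the antisymmetry of the wedge product.

For $\beta\ne0$, the space $\mathcal M_0(\beta)$ has virtual dimension zero. By (F3), we may integrate over the marked points first. Up to a factor depending only on $k$ and $\beta$, the number $p(m_{k,\beta}(c_1,\dots,c_k))$ is then the virtual integral over $\mathcal M_0(\beta)$ of
$$\sum_\gamma\ \int_{t_0<t_1<\dots<t_k<t_0+1}\gamma^*\theta(t_0)\,\gamma^*c_1(t_1)\cdots\gamma^*c_k(t_k).$$
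Here $t_0\in\mathbb R/\mathbb Z$, and $\gamma$ runs over the lifts to $\hat L$ of the boundary of the disc. Only finitely many lifts meet the support of $\theta$, and they are closed because $\nu(\beta)=0$.

Summing over cyclic permutations removes every restriction on the position of $t_0$ relative to the other points. This produces the factor $\oint_\gamma\theta=\oint_\gamma d\sigma=0$. $\Box$

### 5.3 A family of solutions

Let $X_i,Y_i$ be non-commuting variables, one pair for each handle of $\Sigma$. We call a term of a series *small* if it has length at least two in these variables or is divisible by $T^\varepsilon$.

**Proposition 5.** *There is a series*
$$b(X,Y)=\sum_i(X_i\xi_i+Y_i\eta_i)+\text{small terms},$$
*with coefficients in $D^1\otimes\Lambda$, such that for every algebra $A$ and all $X_i,Y_i\in A\otimes T^\varepsilon\Lambda$,*
$$\sum_i[X_i,Y_i]=0\ \Longrightarrow\ F(b(X,Y))=0.$$

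*Proof.* We use Kuranishi's method. Choose a closed $v\in D^2$ with $p(v)=1$. The map $c\mapsto c-p(c)v$ sends closed forms to exact forms. Hence there are linear maps $h:D^2\to D^1$ and $h':D^3\to D^2$ with
$$c=dhc+h'dc+p(c)v\qquad(c\in D^2).$$
Solve the equation
$$b=\sum_i(X_i\xi_i+Y_i\eta_i)-h\big(F(b)-db\big)$$
by iteration. Applying the preceding identity to $c=F(b)-db$ gives
$$F(b)=h'dF(b)+fv,\qquad f=p(F(b)).$$
If $f$ vanishes at given values of the variables, then $F(b)=h'dF(b)$. By (8), this forces $F(b)=0$.

By Lemma 4, the series $f$ is a sum of commutators. In particular it has no constant or linear term. Modulo $T^\varepsilon$, its quadratic part is $\pm\sum_i[X_i,Y_i]$.

By Appendix A, a substitution that changes the variables by small terms turns $f$ into $\pm\sum_i[X_i,Y_i]$ exactly. We make this substitution in $b$. $\Box$

## 6 A defect of arbitrary rank

In this section we assume that $Q\not\cong S^3$ and derive a contradiction. This proves the Theorem.

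**Step 1: the defect.**

Let $Q'$ be a prime summand of $Q$, with fundamental group $G'$. By the Poincaré conjecture [12], $G'\neq1$. We choose a representation $M\ne0$ of $G'$ such that, with $A=\mathrm{End}(M)$,
$$M^{G'}=0,\qquad H_1(G';A)=0.\tag{11}$$

If $G'$ is finite, any non-trivial irreducible representation will do. If $G'$ is infinite, then $Q'$ is aspherical and we take $M=\mathbb CG'$. In this case $A$ is coinduced, and Poincaré duality gives $H_1(G';A)=H^2(G';A)=0$. The other free factors of $G$ act trivially on $M$.

Let $R=R(A)$. Define $\rho$ to agree with $\rho_0$ on $\Gamma$, and put
$$\rho(q)=(\dots,1,1,q,1,1,\dots)\qquad(q\in G),$$
with $q$ in position zero.

Let $I\subset R$ be the ideal generated by the sequences of finite support. Then $R/I=R_-\times R_+$, where $R_\pm$ is formed from the germs of sequences at $\pm\infty$. In these quotients $\rho$ and $\rho_0$ coincide. We call the images of a form in $C(R_\pm)$ its *germs*.

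**Step 2: the cohomology of the defect.**

We establish two facts.

(i) $H^0(L;R_1)=0$.

An invariant element $aS$ commutes with $S$, so the sequence $a$ is constant. It also commutes with $\rho(q)$. In position zero this says $qa=a$. Thus the image of $a$ lies in $M^{G'}=0$.

(ii) *Every closed form in $\Omega^2(L;I_0)$ can be written as $d\delta$, where $\delta\in\Omega^1(L;R_0)$ has germs $\sum_iu_i\xi_i$ at $-\infty$ and $\sum_iv_i\eta_i$ at $+\infty$, with $u_i,v_i\in A$.*

The module $I_0$ is induced from the action of $\pi_1\hat L$ on the entry in position zero. Poincaré duality and Shapiro's lemma give
$$H^2(L;I_0)=H_1(\pi_1\hat L;A).$$

The group $\pi_1\hat L$ is the free product of $K$ and the groups $\pi_1Q_n$. All its free factors act trivially on $A$, except for the copy of $G'$ in $\pi_1Q_0$. By (11), the finiteness of $H_1(Q)$ and the Mayer–Vietoris sequence,
$$H_1(\pi_1\hat L;A)=H_1(\Sigma)\otimes A.$$
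Consequently $H^2(L;I_0)$ is spanned by the forms $u\,\theta\wedge\xi_i$ and $v\,\theta\wedge\eta_i$ on $\hat L$, with $u,v\in A$.

Up to sign, these forms have the primitives $(\sigma-1)u\xi_i$ and $\sigma v\eta_i$. The primitives are well defined in the presence of the defect, because $\xi_i$ and $\eta_i$ vanish on $Q_0$. They have germs of the required kind, which proves (ii).

**Step 3: solving the equation of index zero.**

By Proposition 5, both $b(X,0)$ and $b(0,Y)$ solve $F=0$ for $\rho_0$, whatever the values $X_i,Y_i\in A\otimes T^\varepsilon\Lambda$. We look for
$$b\in\Omega^1(L;R_0)\otimes T^\varepsilon\Lambda\quad\text{with germs}\quad b(X,0)\text{ at }-\infty,\quad b(0,Y)\text{ at }+\infty.\tag{12}$$
The two conditions are transverse, like the conditions imposed on representations by the two handlebodies of a Heegaard splitting of $S^3$.

For every $b$ as in (12), the germs of $F(b)$ vanish. Hence $F(b)\in\Omega^2(L;I_0)\otimes\Lambda$.

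Start with $X=Y=0$ and any $b$ satisfying (12). Then $F(b)\equiv0\bmod T^\varepsilon$.

Suppose inductively that $F(b)\equiv0\bmod T^\lambda$, with $\lambda\geq\varepsilon$. By (8), the coefficients of $F(b)$ of order less than $\lambda+\varepsilon$ are closed. By (ii), there are $\delta,u_i,v_i$, all divisible by $T^\lambda$, such that
$$F(b)+d\delta\equiv0\bmod T^{\lambda+\varepsilon},$$
and such that the germs of $\delta$ are $\sum u_i\xi_i$ and $\sum v_i\eta_i$.

The form of the series in Proposition 5 gives
$$b(X+u,0)\equiv b(X,0)+\sum u_i\xi_i,\qquad b(0,Y+v)\equiv b(0,Y)+\sum v_i\eta_i\pmod{T^{\lambda+\varepsilon}}.$$
Every pair of germs can be lifted. So there is a $b'\equiv b+\delta\bmod T^{\lambda+\varepsilon}$ which satisfies (12) with the parameters $X+u$ and $Y+v$. By (9), $F(b')\equiv0\bmod T^{\lambda+\varepsilon}$.

After finitely many steps we reach a $b$ with $F(b)=0$.

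**Step 4: the contradiction.**

By (7), the full curvature $\mathcal K(b)$ is now a zero-form with values in $R_1$. If it were non-zero, its leading coefficient would be closed, by the Bianchi identity. This is excluded by (i). Thus $b$ is a bounding cochain for $(R,\rho)$.

Its germ at $-\infty$ is a bounding cochain for $R_-$, where $\rho$ is trivial on $G$. Proposition 2 gives $\rho(Z)=0$ in $R_-$. But $\rho(Z)=\psi(Z')S$, which is invertible by (6).

Hence $Q\cong S^3$. Together with Corollary 3, this proves the Theorem. $\Box$

## 7 Outlook

The Theorem does not complete the classification of orientable Lagrangian three-manifolds in $\mathbb C^3$. It says nothing about manifolds which have no summand $S^1\times S^2$ and at least two prime summands with $b_1>0$.

Our argument stops at equation (5). A summand with $b_1>0$ on which the local system is trivial contributes to $H^2$, and discs of Maslov index zero may produce an obstruction there. Such a summand cannot be switched off at the ends of the cyclic cover, as $Q$ was above.

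## Appendix A: A normal form for sums of commutators

In this appendix we justify the substitution used in Proposition 5. It is a formal non-commutative Darboux lemma; compare [15].

All exponents of $T$ in that proof are sums of areas of discs, so each is zero or at least $\varepsilon$. Give a monomial $T^\lambda w$ the weight $|w|+2\lambda/\varepsilon$, where $|w|$ is the length of the word $w$. The small terms are then exactly the terms of weight at least two.

After a change of sign we have
$$f=\sum_i[X_i,Y_i]+f',$$
where $f'$ is a sum of commutators of weight at least $r$, and initially $r=3$. Repeated use of the identity $[uv,w]=[u,vw]+[v,wu]$ gives
$$f'=\sum_i\big([X_i,P_i]+[Q_i,Y_i]\big),$$
with series $P_i,Q_i$ of weight at least $r-1$.

Substitute $X_i-Q_i$ for $X_i$ and $Y_i-P_i$ for $Y_i$. The result is again a sum of commutators. It differs from $\sum_i[X_i,Y_i]$ by terms of weight at least $2r-2\geq r+1$.

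We iterate this step. The composed substitutions converge with respect to the weight. Their limit changes the variables by small terms and carries $f$ to $\sum_i[X_i,Y_i]$.
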